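# Invariance of white noise for the focusing and defocusing modified KdV equations on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee, Pavlović, Staffilani and Visciglia proved that the renormalized complex mKdV equation preserves a Gibbs measure on $H^{1/2-}(\mathbb T)$. We go a full derivative lower, to the measure attached to the mass. We construct a global flow on white noise, as a limit of gauge transforms of the solutions they study, and prove that it preserves white noise. The result holds for both signs and every noise intensity. It also holds for real mKdV and for cubic NLS.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing). The complex mKdV equation and its renormalized form are
$$u_t+u_{xxx}=6\sigma|u|^2u_x,\tag{1}$$
$$w_t+w_{xxx}=6\sigma\Big(|w|^2w_x-w_x\!\int|w|^2-iw\operatorname{Im}\!\int\bar ww_x\Big).\tag{2}$$
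Their smooth solutions differ by a *gauge transformation* $u\mapsto e^{iat}u(t,x+bt)$ with $a,b\in\mathbb R$.

Chapouto [C] proved that (2) is globally well-posed in $\mathcal FL^{s,p}$ for $s\ge\frac12$ and $1\le p<\infty$. In particular, for $u\in\mathcal FL^{1/2,3}$ the smooth solutions with data $P_{\le N}u$ converge in that space, locally uniformly in time, to the solution with data $u$.

### Previous results

* Kenig, Nahmod, Pavlović, Staffilani and Visciglia [KNPSV] constructed invariant measures for (1) from the conservation laws $E_5,E_7,\dots$.
* Lee, Pavlović, Staffilani and Visciglia [LPSV] proved, for both signs, that (2) preserves the Gibbs measure attached to $E_3=\int|u_x|^2+\sigma|u|^4$. This measure lives on $H^{1/2-}$.
* For real mKdV, invariance of the Gibbs measure is due to Bourgain [B2]. In the defocusing case, Chapouto and Forlano [CF] constructed invariant measures on $H^s$ for $0<s<\frac12$, and posed the problem of going below $L^2$.
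* The deterministic theory of Kappeler and Molnar [KM] reaches $\mathcal FL^{0,p}$ with $p<\infty$. These spaces do not contain white noise.
* The measure attached to $E_1=\int|u|^2$ is white noise, which lives just below the scaling-critical space $H^{-1/2}$. Oh, Quastel and Valkó [OQV] showed that it is a weak limit of invariant measures for mKdV and cubic NLS, but did not construct a flow.
* Flows preserving white noise are known for KdV [QV, KMV]. A recent preprint of Deya [D] constructs one for defocusing cubic NLS.

To my knowledge, no flow on white noise was known for mKdV, real or complex, with either sign.

### New results

Fix $\beta>0$. Allowing every $\beta$ covers every period, by scaling. With independent standard complex Gaussians $g_n$, put
$$\xi=\beta^{-1/2}\sum_{n\in\mathbb Z}g_ne^{2\pi inx},\qquad \xi^\varepsilon=S_\varepsilon\xi,\qquad S_\varepsilon=(1-\varepsilon^2\partial_x^2)^{-1/2}.$$
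The law $\mu_\varepsilon$ of $\xi^\varepsilon$ is the Gaussian measure of [LPSV], with the parameters of [OQV].

**Theorem 1.** *Let $\sigma=\pm1$ and $\beta>0$. There are real Borel functions $a(u),b(u)$ of the initial datum, independent of $\varepsilon$, with the following properties. Let $w$ solve (2) with $w(0)=u$, and put*
$$\Phi_tu=e^{ia(u)t}\,w(t,\cdot+b(u)t).$$

1. *As $\varepsilon\to0$, $\Phi_t\xi^\varepsilon$ converges in probability in $C([-t_*,t_*];H^{-s})$, for all $t_*<\infty$ and $s>\frac12$. Call the limit $\Psi_t\xi$.*
2. *For every $t$, $\Psi_t\xi$ has the law of $\xi$. Moreover $\Psi_0\xi=\xi$, and for all $t,t'$ we have $\Psi_{t+t'}\xi=\Psi_t\Psi_{t'}\xi$ almost surely.*
3. *For each $\varepsilon$, $\Phi_t$ preserves the Gibbs measure $\exp(-\sigma\beta\varepsilon^2\int|u|^4)\,d\mu_\varepsilon$, with any mass cutoff. In addition,*
$$\sup_{t\in\mathbb R}\|(\Phi_t)_*\mu_\varepsilon-\mu_\varepsilon\|_{TV}\to0\qquad(\varepsilon\to0).$$

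**Theorem 2.** *Theorem 1 also holds, for both signs, for:*

1. *real mKdV with real white noise, with $a=0$ and with $\beta/2$ in the Gibbs weight;*
2. *the cubic NLS $iu_t+u_{xx}=2\sigma|u|^2u$ in place of (2).*

The renormalization is a gauge transformation, as in the passage from (1) to (2). Its two constants are defined spectrally and are not explicit. Solutions are understood as limits for the regularization $S_\varepsilon$; no other uniqueness statement is claimed.

### Method

We factor the flow into commuting flows attached to small rectangles in the spectral plane. A Phragmén–Lindelöf argument shows that a rectangle at distance $n$ moves a given Fourier coefficient by $O(n^{-3/5})$, *uniformly in time*. These errors are not summable, but they are square summable, and a martingale inequality adds them up. No action-angle variables are needed, which is why the focusing case is accessible.

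Approximation by commuting flows comes from Killip and Vişan [KV]. Contour integrals of the quasimomentum are used in [KM]. Wick series for the transfer matrix and a harmonic problem for the frequencies also appear in [D]. We further use Zakharov–Shabat dressing, Campanato iteration and Hall's lemma.

**Conventions.** Constants $C,C_1,C_2$ appearing in exponents are absolute. The number $\delta>0$ is a fixed absolute constant, small in terms of these exponents. Multiplicative constants may depend on $\beta$ and on their subscripts. Matrix norms are operator norms.

## 2. Isospectral flows

For $u\in L^2(\mathbb T)$ let
$$L(z)=-izJ+U,\qquad J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad U=\begin{pmatrix}0&u\\ \sigma\bar u&0\end{pmatrix}.$$
Solve $F_x=LF$ with $F(0,z)=I$, and set
$$\Delta(z)=\tfrac12\operatorname{tr}F(1,z),\qquad T(x,z)=i\big(F(x,z)F(1,z)F(x,z)^{-1}-\Delta(z)\big).$$
The matrix $T$ is traceless and periodic in $x$, and $T^2=1-\Delta^2$. It satisfies $T_x=[L,T]$, that is,
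$$T_{11}'=uT_{21}-\sigma\bar uT_{12},\quad T_{12}'=-2izT_{12}-2uT_{11},\quad T_{21}'=2izT_{21}+2\sigma\bar uT_{11}.\tag{3}$$

We use the following standard facts [FT].

* $F$ and $T$ are entire in $z$ and are $O(e^{|\operatorname{Im}z|})$ for $x\in[0,1]$. They are smooth in $u\in L^2$, with derivatives bounded on bounded sets.
* If $\sigma=-1$, then $F$ is unitary for real $z$. If $\sigma=1$, then $\Delta^{-1}([-1,1])\subset\mathbb R$.
* $\partial\Delta/\partial\bar u=-\frac{i\sigma}2T_{12}$, and the functionals $\Delta(z)$ Poisson commute.
* Put $M^\#(z)=\mathsf c\,\overline{M(\bar z)}\,\mathsf c^{-1}$, where $\mathsf c=\begin{pmatrix}0&1\\\sigma&0\end{pmatrix}$. Then $F^\#=F$ and $T^\#=-T$.

### Contour flows

Let $\gamma$ be a positively oriented rectangle or circle, symmetric about $\mathbb R$. Let $f\in C(\gamma)$ satisfy $f(\bar\lambda)=\overline{f(\lambda)}$. The *contour flow* of $(\gamma,f)$ is
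$$\partial_tu=X(u):=\frac i\pi\oint_\gamma f(\lambda)T_{12}(\cdot,\lambda)\,d\lambda.\tag{4}$$
This is an ODE in $L^2$, generated by the real Hamiltonian $\frac{2i\sigma}\pi\oint f\Delta$. It conserves mass because $\int T_{11}'=0$, so it is global. It preserves smoothness, and any two contour flows commute.

For $z\notin\gamma$ define
$$V(x,z)=-\frac1{2\pi}\oint_\gamma\frac{f(\lambda)T(x,\lambda)}{\lambda-z}\,d\lambda,\qquad \partial_tG=VG,\qquad G|_{t=0}=I.$$
By (3), $\partial_tL=V_x-[L,V]$. Writing time as a superscript, we obtain
$$G_x=L^tG-GL^0,\qquad F^t(x)=G(x)F^0(x)G(0)^{-1},\qquad T^t=GT^0G^{-1}.\tag{5}$$
In particular $\Delta$ is conserved. The matrix $G$ is periodic in $x$, $\det G=1$, $G^\#=G$, and $G\to I$ as $z\to\infty$.

Suppose $f=\Theta/y$, where $\Theta$ and $y$ are holomorphic near $\gamma$ and $y^2=1-\Delta^2\ne0$. Then the inner and outer parts of $V$ and $G$ extend holomorphically across $\gamma$, and $V_{\rm in}-V_{\rm out}=-i\Theta T^t/y$. Hence
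$$G_{\rm in}=G_{\rm out}\exp(-it\,\Theta\,T^0/y),\tag{6}$$
because both sides solve the same ODE in $t$.

When $y^2=1-\Delta(z)^2\neq0$, the matrix $y+T^0$ has rank one and adjugate $y-T^0$. Taking adjugates preserves norms, so
$$\|G(y+T^0)\|\,\|G(-y+T^0)\|=\|y+T^t\|\,\|y+T^0\|.\tag{7}$$
By the symmetry $\#$, the map $(z,y)\mapsto(\bar z,\bar y)$ exchanges the two factors on the left.

### Regular potentials

Write $\mathrm{Iso}(u)=\{w\in L^2:\Delta_w=\Delta_u\}$ and $D_n=B(n\pi,\frac12)$.

**Lemma 3.** *Let $\|u\|_{H^{2/5}}\le M$, where $M\ge2$.*

*(a) The set $\mathrm{Iso}(u)$ is bounded by $CM^2$ in $H^{2/5}$. For $\operatorname{Im}z\ge CM^2$ we have $\Delta=\cos k$, with $k$ holomorphic and $|k-z|\le CM^2/\operatorname{Im}z$.*

*(b) The function $k$ extends to $\{|z|\ge M^C\}\setminus\bigcup D_n$, with $|k-z|\le\frac1{10}$. For $|n|\ge M^C$, the disc $D_n$ contains exactly two zeros of $1-\Delta^2$, and the flow of $(\partial D_n,1/\sin k)$ is $2\pi$-periodic on $\mathrm{Iso}(u)$. Any finite composition $g$ of these "disc flows" with $|n|\ge N\ge M^C$ satisfies*
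$$\|gw-w\|_{L^4}\le M^CN^{-1/20}\qquad(w\in\mathrm{Iso}(u)).\tag{8}$$

*Proof.* A periodic solution of
$$\psi=(\partial-2iz)^{-1}(\sigma\bar u-u\psi^2)\tag{9}$$
gives a Floquet solution proportional to $(1,\psi)$. Its multiplier is $e^{-ik}$, where $k=z+i\int u\psi$.

(a) We follow [KVZ]. For $\eta=\operatorname{Im}z\ge C(1+\|u\|_2^2)$, the right side of (9) is a contraction on the unit ball of $L^\infty$. The solution has $\|\psi\|_\infty\lesssim\eta^{-1/2}\|u\|_2$ and $\|\psi\|_2\lesssim\eta^{-1}\|u\|_2$. This gives the bound on $k$. Substituting (9) once gives
$$\operatorname{Im}k(i\eta)-\eta=\frac\sigma2\sum_n\frac{\eta|\hat u(n)|^2}{\eta^2+\pi^2n^2}+O(\eta^{-2}\|u\|_2^4).$$
Thus $\Delta$ determines $\|u\|_2$. It also determines $\sum_n\frac{\pi^2n^2}{\eta^2+\pi^2n^2}|\hat u(n)|^2$ up to $O(M^4/\eta)$. Multiply by $\eta^{4/5}$ and sum over dyadic $\eta\ge CM^2$ to obtain the $H^{2/5}$ bound.

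(b) Outside the discs, $(\partial-2iz)^{-1}:L^2\to L^\infty$ is uniformly bounded. By Cauchy–Schwarz, $\|(\partial-2iz)^{-1}\bar w\|_\infty\lesssim M^2|z|^{-2/5}$ for $w\in\mathrm{Iso}(u)$. So for $|z|\ge M^C$ the contraction argument gives $\|\psi\|_\infty\lesssim M^2|z|^{-2/5}$. This extends $k$, and Rouché's theorem counts the zeros.

Take $\Theta=1$ and $t=2\pi$ in (6). Then $G$ is entire, so $G=I$, and (5) proves periodicity.

By symmetry there is a second Floquet direction $(\tilde\psi,1)$ with the same bound. The involution $P=T/\sin k$ fixes $(1,\psi)$ and negates $(\tilde\psi,1)$. Hence $P_{11}-1=2\psi\tilde\psi/(1-\psi\tilde\psi)=O(M^4|z|^{-4/5})$. By (3),
$$\hat P_{12}(m,\lambda)=\frac{i\,\widehat{wP_{11}}(m)}{\lambda+\pi m}.$$
If $|m|\le|n|/2$, replacing $P_{11}$ by $1$ gives a function holomorphic in $D_n$. So the $n$-th disc flow changes $\hat w(m)$ by at most $M^C|n|^{-9/5}$. Therefore $g$ changes it by at most $M^CN^{-4/5}$. Use this for $|m|\le N^{1/2}$. For the other frequencies use (a) and $H^{1/4}\subset L^4$. ∎

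For smooth $u$, iterating (9) gives the classical expansions in powers of $1/z$ [FT]. They hold as $z\to\infty$ outside the discs, uniformly on bounded subsets of $C^\infty$. The coefficients of $k-z=O(1/z)$ are the polynomial conservation laws, which bound all Sobolev norms. So $\mathrm{Iso}(u)\cap C^\infty$ is bounded in $C^\infty$.

From (3) and $P^2=I$ one finds $P_{12}\sim\sum_{j\ge1} p_jz^{-j}$, with
$$p_1=iu,\quad p_2=-\tfrac12u',\quad p_3=-\tfrac i4(u''-2\sigma|u|^2u),\quad p_4=\tfrac18(u'''-6\sigma|u|^2u').\tag{10}$$
Thus (1) reads $u_t=-8p_4$. Equivalently, $\partial_tL=V^\circ_x-[L,V^\circ]$, where $V^\circ$ is the polynomial part of $-4iz^3P$.

## 3. Function theory on the spectral curve

For $A\ge10+1/\beta$ let $\Omega=\Omega_A=\{\operatorname{Im}z>A\langle\operatorname{Re}z\rangle^\delta\}$. Consider the conditions:

* **(K1)** $|\Delta(z)|\le A\langle z\rangle^\delta e^{|\operatorname{Im}z|}$ on $\mathbb C$.
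* **(K2)** On $\Omega$ we have $\Delta=\cos k$, where $k$ is holomorphic, $|k-z|\le1+1/\beta$, and $|\operatorname{Re}k|\le1$ on the imaginary axis.

Let $\mathcal K_A$ be the closure, under locally uniform convergence, of the discriminants of smooth potentials that satisfy (K1) and (K2). It is compact and increases with $A$. Its elements satisfy (K1) and (K2), and they determine $k$ uniquely and continuously. By Lemma 3(a), the discriminants of any bounded subset of $H^{2/5}$ lie in some $\mathcal K_A$.

For $\Delta\in\mathcal K_A$ put
$$Z=\{\Delta^2=1\},\qquad\mathcal E=\{s\in\mathbb R:|\Delta(s)|\le1\},\qquad\Sigma=\{(z,y):y^2=1-\Delta(z)^2\ne0\}.$$
We identify $\Omega$ with the sheet $y=\sin k$ over it.

Let $\mathcal H$ be the space of real harmonic functions $h$ on $\Sigma$ that are bounded over bounded sets of $z$ and satisfy
$$h(z,-y)=h(\bar z,\bar y)=-h(z,y).$$
For $h\in\mathcal H$, the modulus $|h|$ is a subharmonic function of $z\notin Z$ that vanishes on $\mathcal E$. One element of $\mathcal H$ is $v=\log|\Delta-iy|$, which equals $\operatorname{Im}k$ on $\Omega$.

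If $\sigma=-1$, then $\mathcal E=\mathbb R$, and we put $v_*=|\operatorname{Im}z|$. If $\sigma=1$, then $\mathcal E=\Delta^{-1}([-1,1])$ by Hurwitz's theorem, and we put $v_*=|v|$. In both cases $v_*$ is continuous and is harmonic off $\mathcal E$. Moreover
$$|\operatorname{Im}z|\le v_*,\qquad\max(v_*,|v|)\le|\operatorname{Im}z|+\log(3A\langle z\rangle^\delta).\tag{11}$$
The first inequality follows from the Herglotz representation and (K2), and the second from (K1).

**Lemma 4.** *Let $s\in\mathbb R$ and $\rho\ge100\log(3A\langle|s|+\rho\rangle^\delta)$. Let $\varphi$ be continuous on $B(s,\rho)\setminus Z$ and subharmonic off $\mathcal E\cup Z$. Suppose that $\varphi\le0$ on $\mathcal E$ and $\varphi\le Y$ everywhere, with $Y\ge0$. Then $\varphi\le\frac23Y$ on $B(s,\rho/10)$.*

*Proof.* Let $H$ be the Poisson integral of the boundary values of $v_*$, and put $\omega=(H-v_*)/(1.01\rho)$. Then $\omega\le1$, $\omega$ is harmonic off $\mathcal E$, and $\omega=0$ on the boundary circle. The maximum principle, which allows finitely many exceptional points, gives $\varphi\le Y(1-\omega)$. On the small disc, Harnack's inequality gives $H\ge\frac9{11}\cdot\frac2\pi\rho$, while $v_*\le0.11\rho$. So $\omega\ge\frac13$ there. ∎

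Define $\varkappa(z)=\varkappa(\bar z)=\operatorname{Re}k(z)$ for $z\in\Omega$, and $\varkappa(z)=\operatorname{Re}z$ at all other points. Put
$$q=4(3\varkappa^2-v^2)v.$$
This function on $\Sigma$ has the symmetries of $\mathcal H$ and equals $4\operatorname{Im}k^3$ on $\Omega$.

**Proposition 5.** *For every $\Delta\in\mathcal K_A$ there is $h\in\mathcal H$ with $|h-q|\le C_A\langle z\rangle^{3/2}$. Any two elements of $\mathcal H$ with $h-q=O(\langle z\rangle^{3/2})$ differ by a multiple of $v$.*

*Proof.* **Step 1: an a priori estimate.** Let $\theta\in\{0,1\}$, $h\in\mathcal H$ and $h-\theta q=O(\langle z\rangle^{3/2})$. We claim that for some $b\in\mathbb R$,
$$|h-\theta q-bv|\le C_A\theta\langle z\rangle^{3/2}.\tag{12}$$
The case $\theta=0$ is the uniqueness statement.

Let $Y(r)=\min_b\sup_{|z|<r}|h-\theta q-bv|$, let $b_r$ be a minimizer, and put $e=h-\theta q-b_rv$. Put $\ell=2Ar^\delta$. Below, $o(1)$ refers to $r\to\infty$, uniformly on $\mathcal K_A$.

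Suppose $|z|\le r/2$ and $|\operatorname{Im}z|\le\ell$, and let $s=\operatorname{Re}z$. On $B(s,r^{1/5})$ we have $|q-12s^2v|\le Cr^{7/5}$, by (11) and (K2). Apply Lemma 4 repeatedly to $|h-(b_r+12\theta s^2)v|$, from radius $r^{1/5}$ down to radius comparable to $\ell$. This gives
$$|e(z)|\le\zeta:=o(1)Y(r)+C\theta r^{7/5}.$$

The half-disc $\{|z-i\ell|<r/4,\ \operatorname{Im}z>\ell\}$ lies in $\Omega$, so $e$ is harmonic there. It is within $\zeta$ of a harmonic function that vanishes on the diameter and is bounded by $Y(r)$. By reflection, for some $|b'|\le CY(r)/r$,
$$|e(z)-b'(\operatorname{Im}z-\ell)|\le CY(r)|z-i\ell|^2/r^2+\zeta$$
in the half-disc. We have $v=\operatorname{Im}z+O(1)$ on $\Omega$, and $|v|\le2\ell$ on the part of $B(0,r)$ where $|\operatorname{Im}z|\le\ell$. Using symmetry for the lower half-plane, we obtain, for fixed small $\eta$,
$$Y(\eta r)\le(C\eta^2+o(1))Y(r)+C\theta r^{7/5}.$$

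Fix $\eta$, and then $r_0=r_0(A)$, so that the coefficient of $Y(r)$ is at most $\frac12\eta^{3/2}$ for $r\ge r_0$. The number $Y_*=\sup_{r\ge r_0}r^{-3/2}Y(r)$ is finite and satisfies $Y_*\le\frac12Y_*+C\theta$. Hence $Y(r)\le C\theta r^{3/2}$. Evaluating at $ir/2$ gives $|b_{2r}-b_r|\le C\theta r^{1/2}$. Summing over dyadic radii proves (12) with $b=b_{r_0}$.

**Step 2: smooth potentials.** Solve (1) with smooth data $u$. Let $\partial_tG=V^\circ G$ at $x=0$, with $G|_{t=0}=I$. Then $G$ is entire, $\|G^{\pm1}\|\le e^{C_ut\langle z\rangle^3}$ for $t>0$, and (7) holds.

The functions $t^{-1}\log\|G(y+T^0)\|$, $t\ge1$, are subharmonic and locally uniformly bounded on $\Sigma$. Let $h$ be an $L^1_{\rm loc}$ limit along a sequence $t\to\infty$. By (7), $h(z,-y)=-h(z,y)$, so $h$ is harmonic. It has the conjugation symmetry and $|h|\le C_u\langle z\rangle^3$. Thus $h\in\mathcal H$.

For large $z$ outside the discs, $G$ maps $(1,\psi^0)$ to $c(t)(1,\psi^t)$ for a scalar $c(t)$. Since $V^\circ=-4iz^3P+O(1/z)$, we have $\dot c/c=-4iz^3+O(1/z)$, uniformly in $t$. By Montel's theorem, on the sheet $y=\sin k$,
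$$h=\operatorname{Im}\Theta^\circ,\qquad\Theta^\circ=\lim it^{-1}\log c(t)=4z^3+O(1/z).\tag{13}$$
Hence $h-q=O(|z|)$ outside the discs. The maximum principle for $|h-12\pi^2n^2v|$ extends this bound to $D_n$. Now apply Step 1.

**Step 3: general $\Delta$.** Approximate $\Delta$ in $\mathcal K_A$ by discriminants of smooth potentials. The corresponding harmonic functions obey a uniform bound by (12), so a subsequence converges locally on $\Sigma$ to the required $h$. ∎

### Normalization

Let $\vartheta\in(\frac12,1)$ be a constant, to be fixed in Section 8. Let $\kappa=\kappa(\Delta)$ be the least positive integer with
$$\min_{\eta\ge\kappa}|\Delta(i\eta)|-1>\vartheta.\tag{14}$$
Then $\kappa\le A+1$, and $|v|$ is bounded below over $i\kappa$. Add a multiple of $v$ to $h$ so that $h$ vanishes over $i\kappa$. We still have $|h|\le C_A\langle z\rangle^3$.

Let $\Theta$ be the holomorphic function on $\Omega$ with $\operatorname{Im}\Theta=h$ whose continuation down the imaginary axis vanishes at $i\kappa$. By uniqueness, $h$ and $\Theta$ do not depend on $A$.

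### Choice of contours

Put $c_j=\operatorname{sgn}(j)|j|^{1+3\delta}$ and $\rho_j=|c_j|^{2\delta}$. Note that $\rho_j=o(c_{j+1}-c_j)$.

**Lemma 6.** *For $|j|\ge j_0(A)$ and $\Delta\in\mathcal K_A$, there is a rational $s$ with $|s-c_j|<\rho_j$ and*
$$|c_j|^{C_1\delta}\min\Big\{1-\Delta(s)^2,\ \min_{0\le\eta\le2\rho_j}e^{-2\eta}|1-\Delta(s+i\eta)^2|\Big\}>\vartheta.\tag{15}$$

*Proof.* The condition is open, so it suffices to find a real $s$.

*Defocusing case.* Suppose $\Delta$ has no zero in $B(c_j,\rho_j)$. Harnack's inequality for $2\rho_j-\log|\Delta|$ gives $\log|\Delta|\ge-C\rho_j$ on the circle $|z-c_j|=\rho_j/2$. By (K2), $\log|\Delta|=|\operatorname{Im}z|+O(1)$ on all but a fraction $o(1)$ of that circle. The mean value property then gives $\log|\Delta(c_j)|\gtrsim\rho_j$, contradicting (K1).

So there is a zero $s$, and it is real. The real entire function $1-\Delta^2$ has order at most one and only real zeros. By Hadamard factorization, $|1-\Delta(s+i\eta)^2|\ge1$. By (11), this quantity is also at least $\sinh^2\eta$. This proves (15).

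*Focusing case.* We use a form of Hall's lemma. Let $Q\ge0$ be superharmonic on the upper half-plane. Then the set
$$\mathcal B=\{s\in(-1,1):Q(s+i\eta)>\Lambda\text{ for some }0<\eta\le\tfrac12\}$$
has measure at most $CQ(i)/\Lambda$.

To see this, cover a compact $\mathcal B'\subset\mathcal B$ by the non-overlapping projections of finitely many horizontal segments in $\{Q>\Lambda,\ \eta\le\frac12\}$. Put the measure $ds/\eta$ on these segments, and let $\mathcal U$ be its Green potential. The Green function $\mathsf g$ of the half-plane satisfies
$$\eta^{-1}\mathsf g(ib,s+i\eta)\le\frac{8b}{4s^2+b^2}+\frac1b\log\Big(1+\frac{2b^2}{s^2}\Big),$$
as one checks separately for $\eta\le b/2$ and $\eta\ge b/2$. Hence $\mathcal U\le C$. Also $\mathcal U(i)\gtrsim|\mathcal B'|$. The maximum principle gives $Q\ge\Lambda\mathcal U/C$, which proves the claim.

Now rescale by $\rho_j$ about $c_j$ and apply this to
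$$Q=2\operatorname{Im}z+2\delta\log|z+i|+\log(2A^2)-\log|1-\Delta^2|.$$
This function is nonnegative by (K1). By (K2), $Q\le3\delta\log|c_j|$ when $|\operatorname{Re}z-c_j|\le\rho_j$ and $\rho_j/2\le\operatorname{Im}z\le2\rho_j$. So $Q\le C\delta\log|c_j|$ on a whole vertical segment, which gives (15). ∎

Let $s_j$ be the first such rational in a fixed enumeration. Define
$$\gamma_j=\partial\big([s_j,s_{j+1}]\times[-\rho_j,\rho_j]\big)\qquad(j\ge j_0\text{ or }j<-j_0),$$
$$\Gamma_j=\partial\big([s_{-j},s_j]\times[-\rho_j,\rho_j]\big)\qquad(j\ge j_0).$$
The top sides lie in $\Omega$. Continue $y=\sin k$ and $\Theta$ down the vertical sides. Both are real on $\mathbb R$ near $s_j$, so by reflection they are holomorphic near each whole contour, and $\operatorname{Im}\Theta=h(z,y)$ there. On $\gamma_j$ and $\Gamma_j$,
$$|y|\gtrsim|c_j|^{-C\delta}e^{|\operatorname{Im}z|},\qquad|\Theta|\le C_A|c_j|^6.\tag{16}$$
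For the second bound, (15), (K1) and Cauchy's estimate show that the vertical sides are at distance at least $|c_j|^{-1}$ from $Z$. Hence $|\nabla h|\le C_A|c_j|^4$ on them, and we integrate from $i\kappa$.

Compactness and uniqueness in Proposition 5 give the following continuity property.

**(C)** *If $\Delta_N\to\Delta$ in $\mathcal K_A$, and we use the base point $\kappa$ and a fixed contour of $\Delta$ also for $\Delta_N$, then $\Theta_N/y_N\to\Theta/y$ uniformly on that contour.*

Let $g^j_t$ and $\Phi^j_t$ be the flows of $(\gamma_j,\Theta/y)$ and $(\Gamma_j,\Theta/y)$. Their coefficients are Borel functions of the conserved quantity $\Delta$, so these flows commute. By Cauchy's theorem,
$$\Phi_t^{j+1}=\Phi^j_t\,g^j_t\,g_t^{-j-1}.\tag{17}$$

## 4. Identification with mKdV

**Proposition 7.** *Let $\|u\|_{H^{2/5}}\le M$, where $M\ge2$. For $|c_j|\ge M^C$, the map $g^j_t$ acts on $\mathrm{Iso}(u)$ as a finite composition of disc flows with $|n|\ge|c_j|/4$. The limit $\Phi_tu=\lim_j\Phi^j_tu$ exists in $L^4$, uniformly in $t$, and defines a group on $H^{2/5}$.*

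*If also $u\in\mathcal FL^{1/2,3}$ and $\hat u(0)\hat u(1)\ne0$, then $\Phi_tu$ is a gauge transform of the solution of (2) with data $u$.*

*Proof.* Join the two zeros in each far disc $D_n$ by a segment. It is a real spectral gap if $\sigma=1$, and it is vertical and symmetric about $\mathbb R$ if $\sigma=-1$. It may reduce to a point. The contours miss these cuts. By reflection, $y$ and $\Theta$ are single-valued for large $|z|$ off the cuts.

On $D_n$ we claim that $\Theta=\omega_n+yf_n$, with $\omega_n\in\mathbb R$ and $f_n$ holomorphic.

* If the zeros are distinct, the double cover of $D_n$ is an annulus. The bounded function $h$ extends over the branch points. The differential $d\Theta$ is odd, and it has no period because $\Theta$ is single-valued on $\partial D_n$. So $\Theta-\omega_n$ is odd, where $\omega_n$ is the value at a branch point. This value is real because $h$ vanishes there.
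* If the zeros coincide, $y$ and $\Theta$ are holomorphic in $D_n$, and $y$ has a simple real zero. Take for $\omega_n$ the value of $\Theta$ at that zero.

The term $yf_n$ does not contribute to (4). Contracting $\gamma_j$ onto the cuts therefore proves the first assertion. By (8) and (17), $\Phi^j_t$ converges uniformly in $t$ and uniformly on $\mathrm{Iso}(u)$. So the limit is a group.

Let $u$ be smooth. By (13) and uniqueness, $\Theta=\Theta^\circ+bk+a$ with $a,b$ real. Deform $\Gamma_j$ to a circle of comparable radius that avoids the discs. By (10), the vector field of $\Phi^j$ at $w$ converges to
$$-2(4p_4+bp_2+ap_1)=-w_{xxx}+6\sigma|w|^2w_x+bw_x-2iaw,$$
uniformly for $w\in\mathrm{Iso}(u)\cap C^\infty$. This set is bounded in $C^\infty$, so $\Phi_tu$ solves the limiting equation. It is therefore a gauge transform of the smooth solution of (2).

For general $u$, put $u_N=P_{\le N}u$, and normalize its $\Theta$ at the base point of $u$. For fixed $j$, (C) shows that the flows on the contour $\Gamma_j$ of $u$, started at $u_N$, converge to $\Phi^j_tu$. The remaining contribution is small uniformly in $N$, by (8). Hence there are real $a_N,b_N$ with
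$$e^{ia_Nt}w_N(t,\cdot+b_Nt)\to\Phi_tu$$
in $L^2$, locally uniformly in $t$. Here $w_N$ solves (2) with data $u_N$, so $w_N\to w$ by [C]. The Fourier modes $0$ and $1$ show that $e^{ia_Nt}$ and $e^{i(a_N+2\pi b_N)t}$ converge uniformly near $t=0$. So $a_N$ and $b_N$ converge. ∎

This defines $\Phi_t$, $a$ and $b$ in Theorem 1, on a set of full $\mu_\varepsilon$-measure for every $\varepsilon$. The functions $a,b$ are Borel, since they are determined by these two Fourier modes.

## 5. The estimate for one rectangle

For $m\in\mathbb Z$ and $z\in\mathbb R$ define
$$K(u)=\sup_{x\in[0,1],\,\lambda\in\mathbb R}\frac{\|F(x,\lambda)\|}{\langle\lambda\rangle^{\delta}},\qquad\mathcal N_{m,z}(u)=\sup_{x\in[0,1]}\Big\|\int_0^xe^{-2\pi imx'}u\,(F\otimes F)(x',z)\,dx'\Big\|.$$
In the focusing case $K=1$. The Phragmén–Lindelöf principle in the two half-planes gives
$$|\Delta(z)|\le CK\langle z\rangle^\delta e^{|\operatorname{Im}z|},\qquad\|T(x,z)\|\le CK^3\langle z\rangle^{3\delta}e^{|\operatorname{Im}z|}.\tag{18}$$

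**Proposition 8.** *Let $\Delta_u\in\mathcal K_A$, let $\gamma$ be $\gamma_j$ or $\Gamma_j$, and let $u^t$ be the corresponding evolution of $u$. Put $n=|c_j|$, $d=u^t-u$ and $K=\max(K(u),K(u^t))$. For every $t\in\mathbb R$,*
$$\|d\|_\infty\le C_AK^3n^{C\delta}\operatorname{length}(\gamma).\tag{19}$$
*If $\gamma=\gamma_j$ and $|m|\le n/10$, then*
$$|\hat d(m)|\le C_AK^Cn^{-3/5}\Big(1+\sum_\pm\mathcal N_{m,\,c_j\pm n^{1/3}}(u)\Big).\tag{20}$$

*Proof.* Fix $t$ and $x$. On $\Sigma$ define
$$W(z,y)=\begin{cases}\log\|G_{\rm out}(y+T^0)\|&\text{for }z\text{ outside }\gamma,\\ \log\|G_{\rm in}(y+T^0)\|-th(z,y)&\text{for }z\text{ inside }\gamma.\end{cases}$$
We have $T^0(y+T^0)=y(y+T^0)$. By (6), the two formulas therefore agree near $\gamma$, on both sheets. So $W$ is subharmonic on $\Sigma$.

Over $\mathcal E$, the function $h$ vanishes and the two factors on the left of (7) are equal. Hence $W\le B(|z|)$ over $\mathcal E$, where $B(r)=\log(3K^3\langle r\rangle^{3\delta})$.

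The function $\varphi=\max_\pm W(z,\pm y)-v_*$ is subharmonic off $\mathcal E\cup Z$. It is bounded above, by (11) and because $G\to I$. Put $\mathcal M(r)=(\sup_{|z|<r}\varphi-B(r))^+$. Lemma 4 gives $\mathcal M(r)\le1+\frac23\mathcal M(10r)$ for $r\ge r_0(A)$. Since $\mathcal M$ is bounded, $\mathcal M(r)\le3$.

Now use $2yG=G(y+T^0)-G(-y+T^0)$, together with (11) and (16). We obtain
$$\|G_{\rm out}\|\le C_AK^3n^{C\delta}\tag{21}$$
on $\gamma$, and hence everywhere outside $\gamma$.

From now on $G=G_{\rm out}$. Expanding the first identity of (5) at $z=\infty$ gives $d=\frac1\pi\oint_\gamma G_{12}\,d\lambda$. This proves (19).

Let $\gamma=\gamma_j$, which lies within $Cn^{3\delta}$ of $c_j$, and put $D=n^{1/3}$. In Cauchy's formula $G(z)=I+\frac1{2\pi i}\oint\frac{G(\lambda)}{z-\lambda}d\lambda$, use
$$\frac D2\Big(\frac1{c_j+D-\lambda}-\frac1{c_j-D-\lambda}\Big)=1+O(n^{6\delta}D^{-2}).$$
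This yields
$$d=iD\big(G_{12}(\cdot,c_j+D)-G_{12}(\cdot,c_j-D)\big)+O_A(K^3n^{C\delta}D^{-2}).\tag{22}$$

Let $z=c_j\pm D$. By (5),
$$\partial_xG_{12}+2izG_{12}=dG_{22}+u(G_{22}-G_{11}).$$
Write $G=F\tilde GF^{-1}$ with $F=F^0(x,z)$. Then $\tilde G_x=F^{-1}(U^t-U^0)GF$. Since $z$ is real, (19) and (21) give $\|\tilde G\|_{W^{1,\infty}}\le C_AK^Cn^{C\delta}$.

The entries of $G$ are bilinear in $F\otimes F$ and $\tilde G$. An integration by parts therefore bounds $\widehat{uG_{11}}(m)$ and $\widehat{uG_{22}}(m)$ by $C_AK^Cn^{C\delta}\mathcal N_{m,z}$. As $|z+\pi m|\ge n/2$,
$$|\hat G_{12}(m,z)|\le C_AK^Cn^{-1+C\delta}(1+\mathcal N_{m,z}).$$
Inserting this in (22) gives (20), with the better exponent $-\frac23+C\delta$. ∎

## 6. Gaussian estimates

**Lemma 9.** *The following hold for $0<\varepsilon\le1$.*

*(a) $K(\xi^\varepsilon)$ and $\mathcal N_{m,z}(\xi^\varepsilon)$ are bounded in $L^p(\mathbb P)$ for every $p<\infty$, uniformly in $\varepsilon,m,z$.*

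*(b) $\mathbb P(\Delta_{\xi^\varepsilon}\notin\mathcal K_A)\le\omega(A)$, where $\omega$ is independent of $\varepsilon$ and $\omega(A)\to0$ as $A\to\infty$.*

*(c) As $\varepsilon\to0$, $F_{\xi^\varepsilon}(\cdot,0)$ converges in probability in $C[0,1]$, and $\Delta_{\xi^\varepsilon}$ converges in probability to some $\Delta^0$.*

*Proof.* The covariance $\mathcal C(x)=\mathbb E\,u(x)\bar u(0)$ of $u=\xi^\varepsilon$ is even and nonnegative, with integral $1/\beta$. Parts (a) and (b) use nothing else about it.

Let $I_l$ be an iterated integral of order $l$ of $u$ and $\bar u$, over an interval of length $\tau$, against a deterministic kernel bounded by $1$. For even $p$, apply Wick's theorem and take absolute values. The resulting majorant is symmetric, so $\mathbb E|I_l|^p\le(l!)^{-p}(lp-1)!!\,(\tau/\beta)^{lp/2}$. Thus
$$\|I_l\|_p\le(Cp\tau)^{l/2}/\sqrt{l!}.\tag{23}$$

(a) Consider a system $Y'=(uB_1(x)+\bar uB_2(x))Y$, with bounded deterministic $B_1,B_2$ and $Y(0)$. The Dyson series and (23) give $\|Y(x)-Y(x')\|_p\le C_p|x-x'|^{1/2}$. By Kolmogorov's criterion, $\sup_x\|Y\|$ is bounded in every $L^p$.

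This applies to $e^{izxJ}F$ for $|\operatorname{Im}z|\le1$. It also applies to the tensor square of this matrix, augmented by the integral defining $\mathcal N_{m,z}$. Finally, the submean inequality gives
$$K^p\le C_p\iint_{|\operatorname{Im}z|\le1}\langle z\rangle^{-p\delta}\sup_x\|F\|^p,$$
whose expectation is bounded when $p\delta>1$.

(b) We may assume that $u$ is smooth. Indeed, convolution with a heat kernel preserves the hypotheses on $\mathcal C$, and $\mathcal K_A$ is closed. Condition (K1) holds with high probability by (a) and (18).

For (K2), fix $z_0\in\mathbb Z+i\mathbb Z$ with $\eta=\operatorname{Im}z_0$ large, and let $z\in B(z_0,2)$. Cut $[0,1]$ into intervals of length $\tau=1/\lceil\sqrt\eta\,\rceil$. Let $\mathsf M$ be $e^{iz\tau}$ times the transfer matrix over one of them. Its Dyson series has free propagator $\operatorname{diag}(1,e^{2izx})$, of norm $1$. Put
$$\alpha(z)=\sigma\int_0^1\mathcal C(x)e^{2izx}dx.$$
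Then $|\alpha|\le1/\beta$, and $\alpha$ is real on the imaginary axis. The terms of the series obey the following bounds.

* The term of order zero is $\operatorname{diag}(1,0)+O(e^{-c/\tau})$.
* The term of order one is off-diagonal and Gaussian, with variance $O(1/\eta)=O(\tau^2)$.
* The term of order two is $O(\tau)$ in $L^p$. Its $(1,1)$ entry is $\sigma\iint_{x>x'}u(x)\bar u(x')e^{2iz(x-x')}$, with mean $\tau\alpha+O(\tau^2)$. The variance of this entry is at most a constant times the squared $L^2$ norm of its kernel, so it is $O(\tau^3)$.
* The remaining terms sum to $O(\tau^{3/2})$ in $L^p$, by (23).

Now use hypercontractivity, holomorphy in $z$, and Chebyshev's inequality. Outside an event of probability $O(\eta^{-N})$ for every $N$, we get
$$\mathsf M=\begin{pmatrix}1+\tau\alpha+O(\tau^{5/4})&O(\tau^{3/4})\\O(\tau^{3/4})&O(\tau^{3/4})\end{pmatrix}$$
for all the intervals and all $z\in B(z_0,1)$.

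Each such matrix preserves the set of lines spanned by vectors $(1,\psi)$ with $|\psi|\le\tau^{1/2}$. On these lines it multiplies the first component by $1+\tau\alpha+O(\tau^{5/4})$. By Brouwer's theorem, the product of the matrices fixes one of the lines. So the larger eigenvalue of $F(1,z)$ is $e^{-iz+\alpha}(1+O(\eta^{-1/8}))$.

There are $O(\eta^{1/\delta})$ lattice points at height $\eta$ within distance $1$ of $\Omega_A$. A union bound gives (K2), with $k=z+i\alpha+O(\eta^{-1/8})$, with probability tending to $1$ as $A\to\infty$.

(c) At $z=0$ the Dyson kernels are constant. The expectation $\mathbb E\,I_l^\varepsilon\overline{I_l^{\varepsilon'}}$ is a sum over pairings. Each term integrates a product of $l$ covariances over a product of two simplices. Each covariance is $1/\beta$ times an even probability density that concentrates at $0$ as $\varepsilon,\varepsilon'\to0$.

Fix one point from each pair, in general position. When the displacements within the pairs are small, membership in the simplices depends only on their signs. These signs are independent and fair. So each term has a limit as $\varepsilon,\varepsilon'\to0$, and $I_l^\varepsilon$ is Cauchy in $L^2$. By (23) and the Hölder bounds in (a), $F(\cdot,0)$ converges in probability in $C[0,1]$.

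Finally, $F(x,z)=F(x,0)\tilde F(x,z)$, where
$$\tilde F_x=-izF(x,0)^{-1}JF(x,0)\,\tilde F.\tag{24}$$
So $F(\cdot,z)$, $T$ and $\Delta$ are Lipschitz functions of $F(\cdot,0)$ on bounded subsets of $C([0,1];SL_2)$, locally uniformly in $z$. This gives the convergence of $\Delta_{\xi^\varepsilon}$. ∎

## 7. Invariant measures close to $\mu_\varepsilon$

Put $R(u)=\varepsilon^{1/2}\|u\|_{L^4}$ and $R_0^4=1/(2\beta^2)$. We have $\varepsilon\mathcal C(0)\to1/(2\beta)$, and $\mathcal C(x)\le C\varepsilon^{-1}e^{-|x|/\varepsilon}$ for $|x|\le\frac12$. So under $\mu_\varepsilon$, the variable $R^4$ has mean $R_0^4+o(1)$ and variance $O(\varepsilon)$. By hypercontractivity, for each $c>0$,
$$\mu_\varepsilon(|R-R_0|>c)=O(\varepsilon^\infty).\tag{25}$$

Define
$$d\nu_\varepsilon=e^{-\sigma\beta(R^4-R_0^4)}d\mu_\varepsilon.$$
On bounded subsets of $L^2$, this density lies in $L^p(\mu_\varepsilon)$ for every $p<\infty$ [B2, LPSV]. As in [LPSV], this follows from Gaussian tail bounds and $\|u\|_4^4\lesssim\|u\|_{W^{1/4,8}}^{8/5}\|u\|_2^{12/5}$.

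**Lemma 10.** *Every contour flow preserves $\nu_\varepsilon$. So do $g^j_t$ and $\Phi^j_t$ on $\{\Delta\in\mathcal K_A\}$, and so does $\Phi_t$.*

*Proof.* Fix $(\gamma,f)$. Let $\chi=\chi(\|u\|_2^2)$ be a smooth compactly supported cutoff. Let $\phi$ be a $C^1$ function of finitely many Fourier modes. Let $Q$ be a smooth even frequency cutoff at scale $N$, equal to $1$ on those modes.

The field $QX$ is divergence free because $X$ is Hamiltonian. Gaussian integration by parts gives
$$\int(X\phi)\chi\,d\nu_\varepsilon=2\int\phi\,\operatorname{Re}\big\langle QX,\ \beta\chi\,(u+\varepsilon^2u^*)-\chi'u\big\rangle\,d\nu_\varepsilon,\qquad u^*=-u''+2\sigma|u|^2u.$$
The right side tends to $0$ as $N\to\infty$, provided that
$$\int(\sigma T_{12}Q\bar w-T_{21}Qw)\,dx\to0\qquad\text{for }w=u\text{ and }w=u^*,$$
with an integrable majorant.

For $w=u$ the limit is $-\int T_{11}'=0$. For $w=2\sigma|u|^2u$ it is $-2\sigma\int|u|^2T_{11}'$. For $w=-u''$, by (3) the integral equals
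$$2i\lambda\int(\sigma T_{12}'Q\bar u+T_{21}'Qu)+2\sigma\int\bar u\,[Q\partial,T_{11}]u.$$
The first term tends to $(2i\lambda)^2\int T_{11}'=0$. Since $u$ is continuous, $T_{11}\in C^1$. By Friedrichs' commutator lemma, the second term tends to $2\sigma\int|u|^2T_{11}'$. This cancels the cubic contribution. On the support of $\chi$, all terms are bounded by a polynomial in $\|u\|_\infty$, which is integrable.

Hence $\int(X\phi)\chi\,d\nu_\varepsilon=0$. Approximating $\phi$ by $\phi\circ P_{\le N}$ extends this to all $\phi\in C^1(L^2)$ with derivative bounded on bounded sets. Applying it to the composition of $\phi$ with the flow proves invariance.

The flow also preserves the restriction of $\nu_\varepsilon$ to any event determined by $\Delta$. So $(\gamma,f)$ may be any countably valued Borel function of $\Delta$. Only countably many contours occur in Section 3, and $\Theta/y$ is a uniform limit of countably valued functions. This covers $g^j_t$ and $\Phi^j_t$. Proposition 7 then covers $\Phi_t$. ∎

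We will use an elementary fact. Let a group $\mathcal G$ preserve a finite measure, and let $\Pi$ be the conditional expectation onto its invariant sets. For $\phi\in L^2$, the function $\Pi\phi$ lies in the $L^2$-closed convex hull of the orbit of $\phi$. Therefore
$$\|\phi-\Pi\phi\|_p\le\sup_{g\in\mathcal G}\|\phi\circ g-\phi\|_p\qquad(1\le p<\infty).\tag{26}$$
The projections of commuting groups commute. Their product is the conditional expectation onto the jointly invariant sets.

**Lemma 11.** *For each $A$ and all small $\varepsilon$, there is a finite measure $\tilde\nu$ on $\{u\in H^{2/5}:\Delta_u\in\mathcal K_A\}$, invariant under all $g^j_t$ and $\Phi^j_t$, with*
$$\|\tilde\nu-\mu_\varepsilon\|_{TV}\le\omega(A)+o(1)\qquad(\varepsilon\to0).$$
*The functions $K$, $\mathcal N_{m,z}$ and $\hat u(m)$ are bounded in $L^p(\tilde\nu)$ for every $p<\infty$, uniformly in $\varepsilon,m,z$.*

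*Proof.* Let $\mathcal I$ be the union of the sets $\mathrm{Iso}(w)$ with $\|w\|_{H^{2/5}}\le\varepsilon^{-1}$ and $\Delta_w\in\mathcal K_A$. It is invariant, and it is compact in $L^2$ by Lemma 3. Since $\mathbb E\|\xi^\varepsilon\|^2_{H^{2/5}}\lesssim\varepsilon^{-9/5}$, we have $\mu_\varepsilon(\mathcal I^c)\le\omega(A)+o(1)$. Let $\nu=1_{\mathcal I}\nu_\varepsilon$, a finite measure.

If $\sigma=1$, then $\nu\le C\mu_\varepsilon$. By (25) and Lemma 9, we can take $\tilde\nu=\nu$.

Let $\sigma=-1$. The density is now unbounded, so we remove the configurations with large $R$ in an invariant way. Consider the following commuting groups:

* the flow $\Phi^{j_0}$;
* each flow $g^j$ with $|c_j|\le\varepsilon^{-C_2}$;
* the group generated by all the remaining flows $g^j$.

For a sufficiently large absolute $C_2$, each element of the last group moves points of $\mathcal I$ by at most $1$ in $L^4$. This follows from Proposition 7 and (8). By (19) with $K=1$, each element of any of the other groups moves points by at most $C_A\varepsilon^{-CC_2\delta}\le\varepsilon^{-1/4}$.

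So every element $g$ of any one of these groups changes $R$ by at most $1$. Put $\mathcal Y=\{R\le R_0+2\}$. By invariance of $\nu$ and (25),
$$\|1_{\mathcal Y}\circ g-1_{\mathcal Y}\|_{L^1(\nu)}=2\nu(\mathcal Y\setminus g^{-1}\mathcal Y)\le2\nu(R_0+1<R\le R_0+2)=O(\varepsilon^\infty).$$
Let $\Pi$ be the product of the $O(\varepsilon^{-C_2})$ projections of these groups. By (26), $\|\Pi1_{\mathcal Y}-1_{\mathcal Y}\|_{L^1(\nu)}=O(\varepsilon^\infty)$.

Set $\tilde\nu=(\Pi1_{\mathcal Y})\nu$. This measure is invariant, and it is within $O(\varepsilon^\infty)$ in total variation of $1_{\mathcal Y}\nu\le C\mu_\varepsilon$. With (25), this gives the total variation bound. On $\mathcal I$ we have $K=1$ and $\mathcal N_{m,z}+|\hat u(m)|\le C/\varepsilon$. So the moment bounds follow from Lemma 9. ∎

## 8. Proof of Theorem 1

We first fix $\vartheta$. The left sides of (14) and (15) form a countable family of functions of $\Delta$, each continuous on every $\mathcal K_A$. Choose $\vartheta$ so that, almost surely, none of them equals $\vartheta$ at $\Delta^0$. Then $\kappa$ and each $s_j$ are locally constant on $\mathcal K_A$ near almost every value $\Delta^0\in\mathcal K_A$.

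Fix $A$ and $t_*$. In Steps 1 and 2, norms are taken in $L^p(\tilde\nu)$ with $p\ge2$, and constants may depend on $A,p,t_*$ but not on $\varepsilon$ or $m$.

**Step 1: summing the rectangles.** Let $\phi(u)=\hat u(m)$ and $j\ge j_m:=\max(j_0,10|m|)$. By (17), $\Phi^{2j}_t$ is the composition of $\Phi^j_t$ with finitely many flows $g^l_t$, all with $|l|\ge j$. Let $\Pi_l$ be their projections. By (20), Lemma 11, invariance and (26),
$$\|\phi-\Pi_l\phi\|_p\le C|l|^{-3/5}.$$
Applying the $\Pi_l$ to $\phi$ one after another produces a reverse martingale. Since the projections commute, its increments obey the same bounds. Burkholder's inequality gives
$$\Big\|\phi-\prod_l\Pi_l\phi\Big\|_p\le C\Big(\sum_{|l|\ge j}|l|^{-6/5}\Big)^{1/2}\le Cj^{-1/10}.$$
The function $\prod_l\Pi_l\phi$ is invariant under each of these flows. Hence $\mathcal D(t)=\phi\circ\Phi^{2j}_t-\phi\circ\Phi^j_t$ satisfies $\|\mathcal D(t)\|_p\le Cj^{-1/10}$ for all $t$.

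**Step 2: suprema in time.** By (16) and (18), the vector field of $\Phi^j$ is at most $Cj^{16}K^3$ in $L^\infty$. By invariance, $\|\mathcal D'(t)\|_p\le Cj^{16}$. Since $\mathcal D(0)=0$,
$$\Big\|\sup_{|t|\le t_*}|\mathcal D|\Big\|_p^p\le p\int_{-t_*}^{t_*}\|\mathcal D\|_p^{p-1}\|\mathcal D'\|_p\,dt\le Cj^{16-(p-1)/10}.$$
Take $p$ large and sum over $j,2j,4j,\dots$. This gives
$$\Big\|\sup_{|t|\le t_*}|\phi\circ\Phi_t-\phi\circ\Phi^j_t|\Big\|_p\le Cj^{-1/20}\qquad(j\ge j_m).\tag{27}$$
The same argument applied to $\phi\circ\Phi^{j_m}_t$, together with (27), gives
$$\Big\|\sup_{|t|\le t_*}|\widehat{\Phi_tu}(m)|\Big\|_p\le C\langle m\rangle^{16/p}.\tag{28}$$

**Step 3: convergence for fixed $j$.** Along $\Phi^j_t$, the path $\mathsf F(x)=F(x,0)$ obeys
$$\partial_t\mathsf F(x)=V(x,0)\mathsf F(x)-\mathsf F(x)V(0,0).$$
By (24), this is a closed ODE for $\mathsf F$. Its right side, and the right side of (4), are Lipschitz in $(\mathsf F,f)\in C[0,1]\times C(\Gamma_j)$ on bounded sets.

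Also $\|\partial_t\mathsf F\|_\infty\le C_{A,j}K^4$. By invariance, $\sup_{|t|\le t_*}\|\mathsf F\|_\infty$ is therefore bounded in $L^1(\tilde\nu)$, uniformly in $\varepsilon$.

Let $\varepsilon,\varepsilon'\to0$, and discard events of total probability $O(\omega(A))+o(1)$. By Lemma 9 and the choice of $\vartheta$, the data $\xi^\varepsilon$ and $\xi^{\varepsilon'}$ then have the same base point $\kappa$ and the same contour $\Gamma_j$. By (C), their coefficients $f=\Theta/y$ converge in probability. Their initial paths $\mathsf F$ converge by Lemma 9(c). Gronwall's inequality and (4) now give, for each $c>0$,
$$\limsup_{\varepsilon,\varepsilon'\to0}\mathbb P\Big(\sup_{|t|\le t_*}\big|\phi(\Phi^j_t\xi^\varepsilon)-\phi(\Phi^j_t\xi^{\varepsilon'})\big|>c\Big)\le C\omega(A),$$
with $C$ absolute.

**Step 4: conclusion.** Combine Step 3 with (27) and Lemma 11. Let $j\to\infty$, and then $A\to\infty$. It follows that each Fourier coefficient of $\Phi_t\xi^\varepsilon$ is Cauchy in probability in $C[-t_*,t_*]$.

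Given $s>\frac12$, choose $p$ with $2s-32/p>1$. Then (28) makes the high-frequency tail in $C([-t_*,t_*];H^{-s})$ uniformly small in $L^2(\tilde\nu)$. With Lemma 11, this proves part 1.

Invariance of the Gibbs measure is Lemma 10, and mass is conserved. Since $\Phi_t$ also preserves $\tilde\nu$,
$$\sup_t\|(\Phi_t)_*\mu_\varepsilon-\mu_\varepsilon\|_{TV}\le2\omega(A)+o(1)$$
for every $A$. This proves part 3. As $\xi^\varepsilon\to\xi$, it also shows that $\Psi_t\xi$ has the law of $\xi$. Clearly $\Psi_0\xi=\xi$.

For the group law, put $\zeta_\varepsilon=S_\varepsilon^{-1}\Phi_{t'}\xi^\varepsilon$. By part 3, its law tends to white noise in total variation. By part 1, its Fourier coefficients converge in probability to those of $\Psi_{t'}\xi$. The first fact and part 1 give
$$\Phi_{t+t'}\xi^\varepsilon-\Psi_t\zeta_\varepsilon=\Phi_tS_\varepsilon\zeta_\varepsilon-\Psi_t\zeta_\varepsilon\to0$$
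in probability. The two facts and Lusin's theorem give $\Psi_t\zeta_\varepsilon\to\Psi_t\Psi_{t'}\xi$ in probability. Hence $\Psi_{t+t'}\xi=\Psi_t\Psi_{t'}\xi$ almost surely. ∎

## 9. Proof of Theorem 2

**Real mKdV.** Now $\xi$ is real, with covariance $\beta^{-1}$ times the identity. For real $u$, the discriminant is even and $T_{12}(-\lambda)=\sigma T_{21}(\lambda)$. Uniqueness in Proposition 5 gives $\Theta(-\bar z)=-\overline{\Theta(z)}$.

Choose $s_{-j}=-s_j$, and use the two-component contours $\gamma_j\cup(-\gamma_j)$, $j\ge j_0$. Then $f=\Theta/y$ is even. So $X(\bar u)=\overline{X(u)}$, and the flows preserve real potentials. Three points in the proof change.

*Lemma 10.* On real potentials,
$$X=\frac i{2\pi}\oint f\,(T_{12}-\sigma T_{21})\,d\lambda,\qquad-2i\lambda(T_{12}-\sigma T_{21})=\partial_x(T_{12}+\sigma T_{21}).$$
The function $T_{12}+\sigma T_{21}$ is a constant multiple of the gradient of $\Delta$ with respect to real $u$. So $X=\partial_x\nabla H$ for a real functional $H$. The divergence of $QX$ is then the trace of a skew matrix times a symmetric matrix, and it vanishes. The rest of the proof is unchanged, with $\beta/2$ in the weight.

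*Proposition 8.* The proof of (21) does not use that the contour is connected. The function $d$ is the sum of two contour integrals. Apply (22) to each, at the points $c_j\pm D$ and $-c_j\pm D$ respectively. The other component contributes an additional error $O_A(K^3n^{C\delta}D^2/n^2)$, which is admissible.

*Gaussian estimates.* The bound (23) already counts all Wick pairings, and the other variance bounds change only by constants. In (25), $R_0^4=3/(4\beta^2)$.

Lemma 11 and Section 8 now apply as written. Since $\Phi_tu$ and $w$ are both real, $a=0$.

**Cubic NLS.** By (10), the equation is $u_t=-4p_3$. Take for $V^\circ$ the polynomial part of $-2iz^2P$, and put $q=4\varkappa v$, which equals $2\operatorname{Im}k^2$ on $\Omega$. In Proposition 5, replace $12s^2v$ by $4sv$ and $12\pi^2n^2v$ by $4\pi nv$. Then (13) becomes $\Theta^\circ=2z^2+O(1/z)$. In Proposition 7, use Bourgain's global well-posedness in $L^2(\mathbb T)$ [B1] in place of [C]. No other step depends on the equation. ∎
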